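# Scattering and loss of memory in a slowly decaying random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** Final states on observables with diagonal singularities are obtained for a particle in $\mathbb R^3$ moving in a Gaussian random potential that decays like $|x|^{-\gamma}$, for every $0<\gamma<1/2$. Almost surely there are no wave operators, but every density operator has a final state in time mean. On the continuous subspace this state is microcanonical, so that it depends only on the initial energy distribution. The proof rests on a relaxation estimate for weak disorder that holds simultaneously for all initial states, including time reversed ones.

## 1. Introduction.

An isolated quantum system approaches equilibrium when its mean values settle at limits fixed by its conserved quantities. How far a unitary evolution can produce this behavior is an old question of statistical mechanics.

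R. Laura [1] studied it for scattering, using the formalism of I. Antoniou et al., in which states are functionals on observables with diagonal singularities. For a regular localized scatterer he obtained a diagonal state at $t=\infty$, expressed through the Lippmann–Schwinger vectors, and interpreted it as a weak intrinsic irreversibility. This final state is far from equilibrium. If $U$ is the wave operator for $t\to+\infty$, the final momentum density of $U\varphi$ is $|\hat\varphi|^2$, which is arbitrary.

Final states of the same kind exist for long range forces, by the work of R. Lavine [2], W. Amrein, Ph. Martin, B. Misra [3] and J. Dereziński, C. Gérard [4]. They also exist for the $L^p$ potentials of A. Ionescu, W. Schlag [5]. In all these cases the particle acquires a limiting momentum.

Random potentials may decay more slowly. J. Bourgain [6] constructed wave operators on $\mathbb Z^2$ for decay exponents $\gamma>1/2$. I. Rodnianski, W. Schlag [7] constructed modified wave operators in the continuum, and S. Denisov [8] obtained absolutely continuous spectrum in $\mathbb R^3$ for $\gamma>1/2$. We know of no earlier determination of the final state for $\gamma<1/2$.

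For weak homogeneous disorder of strength $\lambda$, relaxation was derived by H. Spohn [9], L. Erdős, H.-T. Yau [10] and L. Erdős, M. Salmhofer, H.-T. Yau [11]. A. Black, R. Drogin, F. Hernández [12, 13] brought matrix concentration and self-consistent equations to the problem. These relaxation results concern finite times and initial states chosen independently of the medium. Recent preprints on the lattice Anderson model treat absolutely continuous spectrum [14], diffusion from localized sources at fixed disorder [15], and equidistribution of eigenvectors in position [16].

In this paper we add to the scatterer of [1] an arbitrarily weak random tail, with any exponent $0<\gamma<1/2$. We prove that the final state still exists in time mean, and that on the continuous subspace it is
$$(\rho_\infty|\,f(p)+K)=\operatorname{Tr}\rho\,\bar f(H).$$
Here $K$ is compact and $\bar f(E)$ is the average of $f$ over the sphere $p^2=E$. The difficulty is that the state at a late time depends on the medium it has still to cross. We therefore prove relaxation for all states at once, using the intrinsic freeness theorem of A. Bandeira, M. Boedihardjo, R. van Handel [17].

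In section 2 we define the model and collect bounds for Gaussian matrices. In section 3 we invert a resolvent in the free probability model, where the Boltzmann collision operator appears. In section 4 we deduce the relaxation of arbitrary states in a box (Theorem 1). In section 5 we obtain the final states in $\mathbb R^3$ (Theorem 2).

## 2. States, observables and Gaussian matrices.

We put $\hbar=2m=1$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $u\in C_c^\infty(\mathbb R^3)$ be real, radial and not identically zero, and let $\xi$ be its convolution with white noise. The Hamiltonian is
$$H=p^2+\langle x\rangle^{-\gamma}\xi(x)+W,\qquad 0<\gamma<\tfrac12 .\tag{2.1}$$
The *scatterer* $W$ is any bounded self-adjoint operator with $\langle x\rangle W$ bounded. Smooth rapidly decreasing kernels $W_{pp'}$ are allowed, and so are bounded potentials of order $1/|x|$.

On a unit cube, $\mathbb P(\sup|\xi|>t)\le Ce^{-ct^2}$. Hence almost surely $H-p^2$ is bounded and relatively compact, and $\sigma_{\rm ess}(H)=[0,\infty)$. Moreover $g(H)-g(p^2)$ is compact for every continuous $g$ with a limit at $+\infty$.

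An *observable* is an operator $O=f(p)+K$, where $f$ is real and continuous with a limit at infinity, and $K$ is compact and self-adjoint. These are the diagonal and regular parts of [1]. We set $\bar f(E)=f(0)$ for $E\le0$. States are density operators, and $(\rho|O)=\operatorname{Tr}\rho O$.

Consider a self-adjoint $n\times n$ matrix $X=A_0+\sum g_iA_i$, with independent standard Gaussians $g_i$ and self-adjoint $A_i$. Define
$$\sigma^2=\Big\|\sum_{i\ge1} A_i^2\Big\|,\qquad v^2=\sup_{\operatorname{Tr}S^*S\le1}\ \sum_{i\ge1}|\operatorname{Tr}A_iS|^2 .$$
Its free model is $X_{\rm free}=A_0+\ell+\ell^*$ with $\ell=\sum A_i\otimes a_i$. The $a_i$ are the creation operators of the full Fock space, so $a_i^*a_j=\delta_{ij}$. Thus $\ell^*Y\ell=\sum A_iYA_i$ for any matrix $Y$, and $\|\ell\|=\sigma$.

We use two published results. The first [18] is
$$\mathbb P(\|X-A_0\|> t\sigma)\le 2n\,e^{-t^2/2}.\tag{2.2}$$
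The second [17, Theorem 2.1] says that, with probability at least $1-e^{-t^2}$, the spectrum of $X$ lies within distance
$$C\big[(v\sigma)^{1/2}(\log n)^{3/4}+vt\big]\tag{2.3}$$
of the spectrum of $X_{\rm free}$, where $C$ is universal. Applied to $\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$, it bounds the least singular value of $X$ from below when $A_0$ is not self-adjoint.

Until the end of section 4 we work in a periodic box. Let $\mathcal F$ be the set of real $f\in C_c^\infty(\mathbb R^3\setminus0)$ with $\bar f=0$. Fix $f\in\mathcal F$, $0<\kappa\le1/100$ and $N\ge20$, and write $F=f(p)$. Constants may depend on $u,f,\kappa,N$, and $\lambda>0$ is always sufficiently small. We set
$$\delta=\frac1{\lfloor\lambda^{-\kappa}\rfloor},\quad \eta=\lambda^2\delta^3,\quad \mu=\lambda^2\delta^2,\quad D=\lambda^2\delta^{-3},\quad M=2\delta^{-6},\quad \Lambda=\log\frac1\lambda .$$
Then $\lambda\le\delta^{100}$, and $\delta\Lambda^n\to0$ for each $n$. "With high probability" means with probability at least $1-e^{-c\Lambda^2}$.

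On the torus of side $L$, with $\lambda^{-20}\le L\le\lambda^{-N}$, the convolution of $u$ with white noise is
$$\xi_L(x)=L^{-3/2}\sum_{k\in(2\pi/L)\mathbb Z^3}\hat u(k)g_ke^{ikx},\qquad g_{-k}=\bar g_k,\quad \mathbb E\,g_k\bar g_{k'}=\delta_{kk'} .$$
Let $b(x)$ be real, measurable and non-random, with $|b|\le\lambda^{25\kappa}$. We consider
$$H_L=p^2+V,\qquad V=(1+b)V_0,\qquad V_0=\lambda\xi_L .$$
Let $V_1$ be the part of $V_0$ with $|k|>\lambda$, and let $\Pi$ be the projection on $|p|\le1/\lambda$. Choose a compact interval $J\subset(0,\infty)$ whose interior contains $\{p^2:p\in\operatorname{supp}f\}$. For $E\in J$ put
$$B_E=(|p^2-E|+D)^{-1/2}.$$
We denote by $E_j=\min J+jD$ the $O(\lambda^{-2})$ grid points in $J$, and write $B_j=B_{E_j}$.

For a scalar or matrix valued function $Y(p)$, the operator $\Phi(Y)=\mathbb E[V_0\Pi YV_0]$ is again a function of $p$:
$$\Phi(Y)(p)=\frac{\lambda^2}{L^3}\sum_{|q|\le1/\lambda}|\hat u(p-q)|^2Y(q)=\lambda^2\!\int w(p-q)Y(q)\,dq+O(\lambda^4),\tag{2.4}$$
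where $w=(2\pi)^{-3}|\hat u|^2$. The second equality is a Riemann sum estimate. It holds whenever $Y$ and its Lipschitz constant are bounded by $\lambda^{-8}$, and $\|Y(q)\|\le C\lambda^2$ for $|q|>1/\lambda$. This covers every use below. In particular,
$$\|\Phi(B_E^2)\|\le C\lambda^2\Lambda.\tag{2.5}$$

With high probability $\|V\|\le2\lambda\Lambda$. Also $\|B_E\|\le\lambda^{-1}$ and $\|(1-\Pi)B_E\|\le2\lambda$. So inserting $\Pi$ on both sides of $B_jVB_{j'}$ changes it by $O(\lambda\Lambda)$.

For a bounded real function $a(x)$, (2.5) shows that $\Pi(B_j+B_{j'})aV_0(B_j+B_{j'})\Pi$ has $\sigma^2\le C\|a\|_\infty^2\delta^3\Lambda$. The field $V_0-V_1$ has pointwise variance $O(\lambda^5)$, so $\Pi B_j(V_0-V_1)B_j\Pi$ has $\sigma^2\le C\lambda$. We apply (2.2) with $t=\Lambda$ to these matrices, taking $a=1+b$ and $a=b$. With high probability, for all $j,j'$,
$$\|B_jVB_{j'}\|\le\delta,\qquad \|B_jVB_j-\Pi B_jV_1B_j\Pi\|\le\delta^{24}.\tag{2.6}$$
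Square root cancellations like the first of these go back to [6, 12, 19]. They control energy scales above $\lambda^2$. Relaxation takes place at the smaller scale $\eta$.

## 3. Free model and collision operator.

Fix $E\in J$ and write $B=B_E$. Let $\Omega$ be the diagonal $M\times M$ matrix with entries $\omega_m=-D+m\eta$, $0\le m<M$. Let $\Theta$ be any complex $M\times M$ matrix with $\|\Theta\|\le\mu$.

Expand $\Pi V_0\Pi=\sum g_iA_i$ in real Fourier modes and form the corresponding $\ell$, so that $\ell^*Y\ell=\Pi\Phi(Y)$. On $\operatorname{Ran}\Pi\otimes\mathbb C^M\otimes\text{Fock}$ we want to invert
$$\mathcal X=B\big(p^2-E-\Omega-i\eta+f(p)\Theta+\ell+\ell^*\big)B .$$

Let $S$ be the sphere $q^2=E$, and define
$$\Sigma(p)=\int\frac{w(p-q)\,dq}{q^2-E-i0},\qquad (\mathcal KZ)(p)=\frac{\pi}{2\sqrt E}\int_S w(p-q)Z(q)\,dS(q).$$
The function $\Sigma$ is radial, bounded and Lipschitz, uniformly in $E$, and $\operatorname{Im}\Sigma=\mathcal K1$. Call $\Gamma$ the value of $\operatorname{Im}\Sigma$ on $S$. Acting on functions on $S$, $\Gamma-\mathcal K$ is the Boltzmann collision operator.

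Since $\hat u$ is radial, analytic and nonzero, $w(p-q)>0$ for almost every $q\in S$, for each $p\in S$. Hence $\Gamma\ge c$, and the symmetric Markov operator $(\mathcal K/\Gamma)^2$ has a continuous strictly positive kernel. By compactness of $J$ these lower bounds are uniform in $E$. Since $f$ has zero mean on $S$, Doeblin's argument gives
$$\sup_S|e^{-s(\Gamma-\mathcal K)}f|\le Ce^{-cs}.\tag{3.1}$$

Put $\nu=q^2-E$ and
$$A(q)=\Omega+i\eta+\lambda^2\Sigma(q)-f(q)\Theta,\qquad G(q)=(\nu-A(q))^{-1}.$$
We have $\|A\|\le2D$ everywhere, and $\operatorname{Im}A\ge c\lambda^2$ for $|\nu|\le4D$. Therefore
$$\|G(q)\|\le C\delta^{-3}(|\nu|+D)^{-1}.\tag{3.2}$$

Let $G_0$ be obtained from $G$ by evaluating $A$ at the point of $S$ in the direction of $q$. It obeys (3.2) for all real $\nu$. The spectrum of this $A$ lies in the upper half plane, so
$$\lim_{R\to\infty}\int_{-R}^RG_0\,d\nu=i\pi.\tag{3.3}$$
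For $|\nu|\le E/2$ the resolvent identity gives
$$\|G-G_0\|\le C\lambda^2|\nu|\,\|G\|\,\|G_0\|\le C\lambda^2\delta^{-6}(|\nu|+D)^{-1}.\tag{3.4}$$

We now evaluate (2.4) in polar coordinates. In the region $|\nu|\le E/2$ the weight $h(\nu)=\frac12|q|\,w(p-q)$ is uniformly Lipschitz. Using $\nu G_0=1+AG_0$,
$$\int hG_0\,d\nu=h(0)\int G_0\,d\nu+\int\frac{h(\nu)-h(0)}{\nu}(1+AG_0)\,d\nu=\int\frac{h\,d\nu}{\nu-i0}+O(D\delta^{-3}\Lambda).$$
Outside this region $G=1/\nu+O(D)$. Together with (3.4) we obtain, uniformly in $p$,
$$\Phi(G)=\lambda^2\Sigma+O(\lambda^4\delta^{-6}\Lambda).\tag{3.5}$$

Next let $Y(q)$ be a matrix function which is bounded and Lipschitz with constants $O(1)$. In $hG^*YG$ replace $G$ by $G_0$, and $h,Y$ by their values on $S$. For $|\nu|\le E/2$ the error is at most $C\delta^{-9}(|\nu|+D)^{-1}$. The region $|\nu|>E/2$ contributes $O(1)$ to the integral, before and after the replacement. Hence
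$$\Phi(G^*YG)(p)=\frac{\lambda^2}{2\sqrt E}\int_Sw(p-q)\Big[\int_{\mathbb R}G_0^*Y(q)G_0\,d\nu\Big]dS(q)+O(\lambda^2\delta^{-9}\Lambda).\tag{3.6}$$

We look for a positive $Y$ that is contracted by the map $Y\mapsto\Phi(G^*YG)$. The term $f\Theta$ is larger than the damping $\eta$, so a constant $Y$ need not work. We add a corrector, as in the perturbed test function method. On $S$ let $Z=1+Z_1$, with
$$Z_1=\int_0^\infty\big(e^{-s\lambda^2(\Gamma-\mathcal K)}f\big)\;e^{-is\Omega/2}(\operatorname{Im}\Theta)e^{is\Omega/2}\,ds,\qquad \operatorname{Im}\Theta=\frac{\Theta-\Theta^*}{2i}.$$
This matrix is Hermitian, and $\|Z_1\|\le C\delta^2$ by (3.1). It solves
$$\lambda^2(\Gamma-\mathcal K)Z_1+\frac1{2i}[Z_1,\Omega]=f\operatorname{Im}\Theta .$$
Therefore, on $S$,
$$\frac{ZA-A^*Z}{2i}=\frac{[Z_1,\Omega]}{2i}+(\eta+\lambda^2\Gamma)Z-f\operatorname{Im}\Theta+O(\mu\delta^2)=\lambda^2\mathcal KZ+\eta Z+O(\lambda^2\delta^4).$$

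Choose $Y(p)=(\mathcal KZ)(p)+\delta^4$ for all $p$. It is Lipschitz, and $\delta^4\le Y\le C$. Since $\eta=\lambda^2\delta^3$, the previous line gives
$$\frac{ZA-A^*Z}{2i}\ge\lambda^2(1+c\delta^3)\,Y\quad\text{on }S .$$
Multiply by $G_0^*$ on the left and by $G_0$ on the right, and integrate over $\nu$. The identity $G_0^*(ZA-A^*Z)G_0=ZG_0-G_0^*Z$ and (3.3) give
$$\lambda^2\int G_0^*YG_0\,d\nu\le\pi(1+c\delta^3)^{-1}Z .$$
The error in (3.6) is less than $\delta^4/2$, so with a new $c>0$
$$\Phi(G^*YG)\le(1-c\delta^3)\,Y .$$

The left side, restricted to $\operatorname{Ran}\Pi$, is $(G\ell)^*Y(G\ell)$. Iterating, we get $\|(G\ell)^n\|^2\le C\delta^{-4}(1-c\delta^3)^n$, and so
$$\|(1+G\ell)^{-1}\|\le C\delta^{-5}.$$
Now $B^{-1}(1+G\ell)^{-1}B=1-(B^{-1}GB^{-1})(B\ell)(1+G\ell)^{-1}B$. We have $\|B^{-1}GB^{-1}\|\le C\delta^{-3}$ by (3.2), and $\|B\ell\|\le C\lambda\Lambda^{1/2}$ by (2.5). It follows that
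$$\|B^{-1}(1+G\ell)^{-1}B\|\le C\delta^{-8}\Lambda^{1/2}.\tag{3.7}$$
The same bound holds with $G^*$ in place of $G$. Indeed, the substitution $(\nu,A)\to(-\nu,-A^*)$ turns $G_0$ into $-G_0^*$ and only replaces $\Omega,\Theta,\operatorname{Re}\Sigma$ by $-\Omega,-\Theta^*,-\operatorname{Re}\Sigma$.

Finally we use the factorization
$$(1+\ell^*G)G^{-1}(1+G\ell)=G^{-1}+\ell+\ell^*+\Pi\Phi(G),$$
which is familiar from free probability (compare [20]). Multiply it by $B$ on both sides. By (3.2), (3.7) and its counterpart for $G^*$, the left side then has an inverse of norm at most $C\delta^{-19}\Lambda$. By (3.5), the right side differs from $\mathcal X$ by $O(\lambda^2\delta^{-3}\Lambda)$. Therefore $\mathcal X$ is invertible and
$$\|\mathcal X^{-1}\|\le\delta^{-20}.\tag{3.8}$$

## 4. Relaxation of arbitrary states in a box.

We return to the Gaussian potential. For $E=E_j$ define, on $L^2\otimes\mathbb C^M$,
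$$\mathbf H=H_L-E-\Omega,\qquad \mathbf H_\Theta=\mathbf H-i\eta+F\otimes\Theta .$$
Consider the Gaussian matrix
$$X=\Pi B\big(p^2-E-\Omega-i\eta+f(p)\Theta+V_1\big)B\Pi .$$
Its free model differs from $\mathcal X$ only by the modes $|k|\le\lambda$, whose contribution has norm $O(\lambda^{1/2})$. By (3.8), its inverse has norm at most $2\delta^{-20}$.

The self-adjoint dilation of $X$ has $\sigma\le1$ and $\log n\le C\Lambda$. Each $g_k$ occurs only in the entries $(q+k,q)$. The Cauchy–Schwarz inequality therefore gives
$$v^2\le2M\lambda^2\sup_{|k|>\lambda}\frac{|\hat u(k)|^2}{L^3}\sum_{|q|,|q+k|\le1/\lambda}B^2(q)B^2(q+k).$$
The summand varies by a bounded factor over a lattice cell, so the sum can be bounded by an integral. In the variables $s_1=q^2$, $s_2=(q+k)^2$ we have $dq=\pi\,ds_1ds_2/2|k|$, after integrating over the azimuth. The integral is at most $C\Lambda^2/|k|$, and so
$$v^2\le CM\lambda\Lambda^2\le C\delta^{94}\Lambda^2 .$$

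For $t=M\Lambda$ the distance (2.3) is less than $\delta^{23}$. Thus $\|X^{-1}\|\le3\delta^{-20}$, except with probability $e^{-M^2\Lambda^2}$. The ball $\|\Theta\|\le\mu$ has a $\lambda^4$-net with at most $e^{CM^2\Lambda}$ points, and changing $\Theta$ by $\lambda^4$ changes $X$ by $O(\lambda^2)$. So, with high probability, $\|X^{-1}\|\le4\delta^{-20}$ for all $E_j$ and all $\|\Theta\|\le\mu$.

On $\operatorname{Ran}(1-\Pi)$ the non-random part of $B\mathbf H_\Theta B$ is within $1/2$ of the identity. Using (2.6) we obtain $\|B^{-1}\Psi\|\le C\delta^{-20}\|B\mathbf H_\Theta\Psi\|$ for $\Psi$ in the domain of $\mathbf H$. Since $\mathbf H_\Theta$ has compact resolvent, it is invertible and
$$\|\mathbf H_\Theta^{-1}\|\le\lambda^{-3}\qquad\text{for all }E_j\text{ and all }\|\Theta\|\le\mu.\tag{4.1}$$
The rest of this section is deterministic. It uses only (4.1), (2.6) and $\|V\|\le2\lambda\Lambda$.

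Take now a Hermitian $\Theta$ with $\|\Theta\|\le1$, and let $\mathbf R(z)=\mathbf H_{z\Theta}^{-1}$. This function is analytic for $|z|\le\mu$, and its norm is at most $\lambda^{-3}$ there. For real $z$ its norm is at most $1/\eta$, by self-adjointness.

Apply the maximum principle to the subharmonic function $\log\|\mathbf R(z)\|$ in the upper and lower half discs. The harmonic measure of the arc at $z$ is $O(|z|/\mu)$, so $\|\mathbf R(z)\|\le C/\eta$ for $|z|\le\mu/\Lambda$. Cauchy's estimate for $\mathbf R'(0)$ gives
$$\|(\mathbf H-i\eta)^{-1}(F\otimes\Theta)(\mathbf H-i\eta)^{-1}\|\le C\Lambda/(\eta\mu).$$
Let $\mathbf P$ be the spectral projection of $\mathbf H$ on $[-\eta,\eta]$. Splitting a general matrix into two Hermitian parts, we conclude that for every $M\times M$ matrix $\Theta$
$$\|\mathbf P(F\otimes\Theta)\mathbf P\|\le C\delta\Lambda\,\|\Theta\|.\tag{4.2}$$

Let $T=2\pi/\eta$ and $\psi_t=e^{-itH_L}\psi$. Suppose first that the energy of $\psi$ lies in $[E-D,E+D)$. Let $\Psi_m$ be its spectral component in $[E+\omega_m,E+\omega_m+\eta)$. Then $\Psi=(\Psi_m)$ lies in $\operatorname{Ran}\mathbf P$, $\|\Psi\|=\|\psi\|$, and
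$$\psi_t=e^{-iEt}\sum_me^{-i\omega_mt}(e^{-it\mathbf H}\Psi)_m .$$
For a measurable function $\theta$ with $|\theta|\le1$, expanding $e^{-it\mathbf H}$ gives
$$\frac1T\int_0^T\theta(t)\langle\psi_t,F\psi_t\rangle\,dt=\sum_{n,n'}\frac{\langle\mathbf H^n\Psi,(F\otimes\Theta^{nn'})\mathbf H^{n'}\Psi\rangle}{n!\,n'!},$$
where
$$\Theta^{nn'}_{mm'}=\frac1T\int_0^T\theta(t)(it)^n(-it)^{n'}e^{i(\omega_m-\omega_{m'})t}dt .$$
The functions $e^{-i\omega_mt}$ are orthonormal in $L^2([0,T],dt/T)$, so $\|\Theta^{nn'}\|\le T^{n+n'}$. Also $\|\mathbf H^n\Psi\|\le\eta^n\|\psi\|$. Taking $\theta=\operatorname{sign}\langle\psi_t,F\psi_t\rangle$ and using (4.2),
$$\frac1T\int_0^T|\langle\psi_t,F\psi_t\rangle|\,dt\le Ce^{4\pi}\delta\Lambda\,\|\psi\|^2.\tag{4.3}$$

To remove the restriction on the energy, let $P_j$ be the spectral projection of $H_L$ on $[E_j,E_j+D)$, with $P_{-1}=0$. Choose $g\in C_c^\infty(J)$ with $Fg(p^2)=F$. Since $\|g(H_L)-g(p^2)\|\le C\|V\|$, we have $F=\sum P_jFP_{j'}+O(\lambda\Lambda)$.

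For $\psi\in\operatorname{Ran}P_j$,
$$B_j(p^2-E_j-iD)\psi=B_j(H_L-E_j-iD)\psi-(B_jVB_j)B_j^{-1}\psi .$$
By (2.6) this gives $(2^{-1/2}-\delta)\|B_j^{-1}\psi\|\le2D^{1/2}\|\psi\|$. Now $[H_L,F]=[V,F]$, and $F$ commutes with each $B_j$. Hence (2.6) also gives $\|P_j[H_L,F]P_{j'}\|\le C\delta D$.

For $|j-j'|\ge2$ the two energy intervals are at distance at least $|j-j'|D/2$. Inverting the commutator on these separated intervals, we get $\|P_jFP_{j'}\|\le C\delta/|j-j'|$. The Schur test then yields
$$F=\sum_j\big[(P_{j-1}+P_j)F(P_{j-1}+P_j)-P_{j-1}FP_{j-1}\big]+O(\delta\Lambda).$$
Estimate (4.3) applies to every term. The squared norms of the corresponding components of $\psi$ add up to at most $3\|\psi\|^2$. Since $\psi$ is arbitrary, the time interval may also be translated. We have proved the following.

**Theorem 1.** *Let $f\in\mathcal F$, $0<\kappa\le1/100$ and $N\ge20$. Let $\lambda$ be small, $\lambda^{-20}\le L\le\lambda^{-N}$, and let $b$ be real and non-random with $|b|\le\lambda^{25\kappa}$. With probability at least $1-e^{-c\log^2\lambda}$, the evolution generated by $H_L=p^2+\lambda(1+b)\xi_L$ satisfies*
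$$\frac1T\int_I|\langle\psi_t,f(p)\psi_t\rangle|\,dt\le\lambda^{\kappa/2}\|\psi\|^2\tag{4.4}$$
*for every $\psi$ and every time interval $I$ of length $T=2\pi/\eta\le2\pi\lambda^{-2-3\kappa}$.*

## 5. Final states and intrinsic irreversibility.

We come back to (2.1), and now $\psi_s=e^{-isH}\psi$. Fix $\beta$ with $2\gamma<\beta<1$, and define the mean of the absolute value over a short window,
$$\mathcal M_t[h]=t^{-\beta}\int_t^{t+t^\beta}|h(s)|\,ds .$$
Choose $\beta_0\in(2\gamma,\beta)$. Then choose $\kappa\le1/100$ with $25\kappa\gamma<1-\beta_0$ and $\gamma(2+3\kappa)<\beta_0$. It is here that $\gamma<1/2$ is needed.

The function $\langle x\rangle^{\beta_0}$ is slowly varying. So there is a cover of $\mathbb R^3$, with bounded overlap, by balls $\mathcal B_i$ with centers $y_i\to\infty$ and radii $r_i=\langle y_i\rangle^{\beta_0}$. There are also real $\phi_i\in C_c^\infty(\mathcal B_i)$ with
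$$\sum\phi_i^2=1,\qquad |\partial^\alpha\phi_i|\le C_\alpha r_i^{-|\alpha|}.$$
Put
$$\lambda_i=\langle y_i\rangle^{-\gamma},\qquad L_i=\lambda_i^{-20-1/\gamma},\qquad b_i=(\langle x\rangle^{-\gamma}/\lambda_i-1)1_{\mathcal B_i}.$$
Periodize the white noise from the cube of side $L_i$ centered at $y_i$. This gives a box Hamiltonian $H_i$ which, for large $i$, agrees with $H-W$ on functions supported in $\mathcal B_i$. By the choice of $\kappa$, we have $|b_i|\le\lambda_i^{25\kappa}$ for large $i$, and the times $T_i$ of Theorem 1 satisfy $T_i/r_i\to0$.

There are $O(R^3)$ centers with $|y_i|\le R$, so the exceptional probabilities in Theorem 1 are summable. Fix a countable subset of $\mathcal F$ that is dense in the supremum norm. By the Borel–Cantelli lemma, almost surely each $f$ in this subset satisfies (4.4) for all but finitely many $H_i$. This event does not involve $W$. We fix such a realization, a scatterer $W$ and such an $f$. Constants may now depend on these choices, but not on the state.

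Take $g\in C_c^\infty(\mathbb R)$ with $Fg(p^2)=F$, and let $\psi=g(H)\varphi$ with $\|\varphi\|=1$. Define
$$m_i(s)=\int_{\mathcal B_i}\big(|\psi_s|^2+|\nabla\psi_s|^2+|\langle x\rangle W\psi_s|^2\big)dx .$$
Then $\sum_im_i(s)\le C$ for all $s$. On the torus,
$$(i\partial_s-H_i)\phi_i\psi_s=[\phi_i,p^2]\psi_s+\phi_iW\psi_s,$$
and the right side has norm at most $Cr_i^{-1}m_i(s)^{1/2}$.

Let $I$ be an interval of length $T_i$, and let $\bar m$ be the average of $m_i$ over $I$. Choose $s_0\in I$ with $m_i(s_0)\le\bar m$. Duhamel's formula gives
$$\|\phi_i\psi_s-e^{-i(s-s_0)H_i}\phi_i\psi_{s_0}\|\le C(T_i/r_i)\,\bar m^{1/2},\qquad s\in I .$$
The kernel of $F$ on the torus is the periodization of its rapidly decreasing kernel on $\mathbb R^3$. So the two quadratic forms differ by $O(1/L_i)$ on functions supported in $\mathcal B_i$. Theorem 1 now gives, for large $i$,
$$\int_I|\langle\psi_s,\phi_iF\phi_i\psi_s\rangle|\,ds\le\varepsilon_i\int_Im_i(s)\,ds,\tag{5.1}$$
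where $\varepsilon_i=C(\lambda_i^{\kappa/2}+T_i/r_i+1/L_i)\to0$.

Let $R=t\log t$, and let $\chi_R$ be a smooth cutoff, at scale $R$, which vanishes for $|x|\le R$ and equals one for $|x|\ge2R$. Then $\|[\chi_R,H]\psi_s\|\le C/R$, and hence
$$\|\chi_R\psi_s\|\le\|\chi_R\psi\|+Cs/R\to0$$
uniformly for $0\le s\le2t$, as $t\to\infty$. The balls contained in $\{|x|>2R\}$ therefore make a vanishing total contribution to $\mathcal M_t$.

When $t$ is large, all the other balls have $T_i\le t^\beta$. For each of them we cover $[t,t+t^\beta]$ by consecutive intervals of length $T_i$, which lie in $[t,t+2t^\beta]$. Summing (5.1), we obtain for large $i_0$ and every unit vector $\varphi$
$$\limsup_{t\to\infty}\mathcal M_t[\langle\varphi_s,F'\varphi_s\rangle]\le C\sup_{i\ge i_0}\varepsilon_i,\qquad F'=g(H)\sum_{i\ge i_0}\phi_iF\phi_i\;g(H).\tag{5.2}$$

The difference $F-F'$ is compact. Indeed, $F-g(H)Fg(H)$ and each $\phi_iF\phi_i$ are compact. The kernel of $F-\sum_i\phi_iF\phi_i$ is that of $F$ multiplied by $\frac12\sum_i(\phi_i(x)-\phi_i(x'))^2$. This factor is bounded, and it tends to zero as $x\to\infty$ with $x-x'$ bounded. By the Schur test the operator is a norm limit of Hilbert–Schmidt operators.

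Now let $O=f(p)+K$ be any observable. The function $f(p)-\bar f(p^2)$ vanishes at zero and at infinity, and its spherical means are zero. It is therefore a uniform limit of members of our countable set. Also $\bar f(p^2)-\bar f(H)$ is compact. Using (5.2), for each $\varepsilon>0$ we can write
$$O-\bar f(H)=O'+K',\qquad \limsup_{t\to\infty}\mathcal M_t[\langle\psi_s,O'\psi_s\rangle]\le\varepsilon\|\psi\|^2\ \text{ for all }\psi,\tag{5.3}$$
with $K'$ compact.

Let $P_c$ be the projection on the continuous subspace of $H$, and let $P_E$ be its eigenprojections. The RAGE theorem [21, Theorem 5.8] states that, for compact $K$,
$$\Big\|h^{-1}\int_0^he^{isH}KP_ce^{-isH}ds\Big\|\to0\quad\text{as }h\to\infty .$$
Applied to $K'^*K'$, it gives $\mathcal M_t[\|K'P_c\psi_s\|]\to0$. On the pure point subspace, $K'$ has norm at most $\varepsilon$ once finitely many eigenvectors are removed. For every unit vector orthogonal to them, (5.3) thus bounds the mean deviation of $O$ from $\bar f(H)$ by $2\varepsilon$. Vectors in $\operatorname{Ran}P_c$ qualify for every $\varepsilon$.

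If $e_n$ is an orthonormal sequence of eigenvectors, (5.3) gives $|\langle e_n,O'e_n\rangle|\le\varepsilon$, while $K'e_n\to0$.

For a general vector, the pure point part has a precompact orbit. Its cross terms with the continuous part therefore vanish in time mean, again by the RAGE theorem. Its own contribution is almost periodic, with mean $\sum_E\langle P_E\psi,OP_E\psi\rangle$. Convergence of $\mathcal M_t$ to zero implies convergence of the time means over $[0,t]$. Finally, dominated convergence extends these statements to density operators. We have obtained the main result.

**Theorem 2.** *Let $0<2\gamma<\beta<1$. For almost every $\xi$, the following holds for every scatterer $W$ and every observable $O=f(p)+K$.*

*(a) Every density operator $\rho$ has a final state:*
$$\lim_{t\to\infty}\frac1t\int_0^t(\rho_s|O)\,ds=\sum_E\operatorname{Tr}(P_E\rho P_EO)+\operatorname{Tr}\big(\rho P_c\bar f(H)\big).\tag{5.4}$$
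*If $\rho=P_c\rho P_c$, then moreover*
$$\lim_{t\to\infty}t^{-\beta}\int_t^{t+t^\beta}\big|(\rho_s|O)-\operatorname{Tr}\rho\bar f(H)\big|\,ds=0.\tag{5.5}$$

*(b) For each $\varepsilon>0$ there is a finite, possibly empty, set of eigenvectors of $H$ such that every unit vector $\psi$ orthogonal to them satisfies*
$$\limsup_{t\to\infty}\mathcal M_t\big[\langle\psi_s,O\psi_s\rangle-\langle\psi,\bar f(H)\psi\rangle\big]\le\varepsilon .$$

*(c) If $(e_n)$ is an orthonormal sequence with $He_n=E_ne_n$, then $\langle e_n,Oe_n\rangle-\bar f(E_n)\to0$.*

Part (b) applies to a subspace of finite codimension, whatever the spectral type of $H$ may be. It excludes wave operators, with any modification of the free phase. Suppose that $e^{itH}e^{-iS(t,p)}$, with $S$ real, converged strongly to an isometry $U$. Choose $f\in\mathcal F$ equal to one on some ball, and take $\varepsilon=1/2$. There is a unit vector $\varphi$ with momenta in that ball such that $\psi=U\varphi$ is orthogonal to the finite set in (b). But then $\langle\psi_s,f(p)\psi_s\rangle\to1$, which contradicts (b).

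The continuous subspace in (5.5) is nonzero for suitable scatterers, in almost every realization. Let $H'$ be (2.1) with $W=0$. By Baire's theorem there is a Schwartz function $\varphi$ whose spectral measure for $H'$ charges every rational interval in $(0,\infty)$. If this measure has an absolutely continuous part, then $P_c\ne0$ already for $W=0$.

Otherwise we use the theorem of R. del Rio, N. Makarov, B. Simon [22]. It states that if $A$ has a cyclic vector $\varphi$ and no absolutely continuous spectrum, then $A+\alpha|\varphi\rangle\langle\varphi|$ is purely singular continuous in the interior of any given interval of $\sigma(A)$, for a dense set of $\alpha$. On the cyclic subspace of $\varphi$ this gives $P_c\neq0$ for arbitrarily small $W=\alpha|\varphi\rangle\langle\varphi|$. Theorem 2 covers these scatterers, because its exceptional set does not depend on $W$.

## 6. Conclusions.

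Final states on observables with diagonal singularities do not require wave operators or a limiting momentum. With a Gaussian tail of any exponent $0<\gamma<1/2$, every density operator has the final state (5.4). On the continuous subspace it is
$$(\rho_\infty|O)=\int\bar f(E)\,d\mu_\rho(E),$$
where $\mu_\rho$ is the initial energy distribution. Two such states have the same final state whenever they have the same $\mu_\rho$. Since $\mu_\rho$ is conserved, no further loss of information is possible.

In [1] the collision superoperator vanishes, and every momentum density can be a final one. Here the spectral gap (3.1) of the collision operator selects the uniform distribution on each energy shell.

The irreversibility found in [1] appears only at infinite time, because at finite times the motion can be reversed. Theorem 1 limits what a reversal can achieve. In every interval of length $T$, a normalized state can have $|\langle f(p)\rangle|>\varepsilon$ for at most a fraction $\lambda^{\kappa/2}/\varepsilon$ of the time. This holds even if the state was prepared with complete knowledge of the medium.

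We have proved convergence in mean over windows of length $t^\beta$, for any $\beta\in(2\gamma,1)$, and not convergence at every large time. We have not determined the spectral type for $W=0$, and the exponent $\gamma=1/2$ is not covered.
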